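\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\enspace}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\title{Vertex-Transitive Graphs of Large Girth and Hamilton Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is conjectured that all but finitely many connected vertex-transitive
graphs are hamiltonian. Most of the known cases either restrict the
automorphism group or require large valence. We prove the conjecture, in
every fixed valence $d\ge3$, for graphs with no very short cycles: every
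connected vertex-transitive graph of valence~$d$, order~$n$, and girth at
least $C_d\log\log n$ has a Hamilton cycle. Nothing is assumed about the
structure of the group or the expansion of the graph.
\end{abstract}

\section{Introduction}

Lov\'asz asked in 1969 whether every connected vertex-transitive graph has a
Hamilton path, and Thomassen conjectured that all but finitely many of them
have a Hamilton cycle. One line of attack restricts the group. Extending work
of K.~Keating and D.~Witte \cite{KW}, E.~Dobson, H.~Gavlas, J.~Morris, and
D.~Witte \cite{DGMW} settled the case where some transitive group of
automorphisms has a cyclic commutator subgroup of prime-power order, and
F.~Maghsoudi, D.~Maru\v si\v c, and B.~Miraftab \cite{MMM} recently settled
the graphs of prime-power order. A second line assumes that the valence is
large: linear in the order~$n$ \cite{CHM}, at least $n^{1-c}$ for Cayley
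graphs \cite{BDMP}, or large enough in terms of an expansion hypothesis
\cite{BJ}, \cite{DMMPS}. For a general vertex-transitive graph of small
valence, J.~Ma and Z.~Zhao \cite{MZ}, improving on B.~Li and A.~Methuku
\cite{LM}, have found a cycle through a constant fraction of the vertices.

The groups in \cite{DGMW} and \cite{KW} are close to being abelian. Here we
turn to the opposite extreme, where the graph looks locally like a tree, and
show that no further hypothesis is then needed, even for cubic graphs.

\begin{thm}\label{main}
For every $d\ge3$ there is a constant $C_d$ such that every connected
vertex-transitive graph of valence~$d$, order~$n$, and girth at least
$C_d\log\log n$ is hamiltonian.
\end{thm}

The girth can be as large as a constant times $\log n$, so the following
consequence covers all the usual families of large girth.

\begin{cor}
Let $d\ge3$ and $\alpha>0$. All but finitely many connected vertex-transitive
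graphs of valence~$d$ whose order~$n$ and girth~$g$ satisfy
$g\ge(\log n)^\alpha$ are hamiltonian.
\end{cor}

For example, this girth condition holds almost surely for the Cayley graph on
two random elements of an alternating group, of a simple group of Lie type of
bounded rank, or of a simple classical group over a fixed field \cite{Eb},
\cite{GHSSV}, \cite{LS}. The theorem also applies to very poor expanders. If
$x,y$ generate $\mathrm{SL}_2(p)$ with girth at least $c\log p$ \cite{Mar},
and $p$ is large, then it applies to $\mathrm{SL}_2(p)\times\mathbb Z_t$ with
generators $(x,1)$ and $(y,0)$ for every $t\le\exp(p^{c'})$, where the
diameter may be $n^{1-o(1)}$. It does not cover graphs of bounded girth, and
the full conjecture remains open.

The proof has two parts. We first build a sparse subgraph that can complete a
suitable family of paths to a Hamilton cycle. We then cover the remaining
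vertices by such paths, by rounding a fractional $2$-factor at random and
comparing the outcome with the same process on the universal cover. Several
ingredients are adapted from earlier work. Robustly matchable templates are
due to R.~Montgomery \cite{Mo}, and our switches are variants of the absorbers
and comparators in \cite{Mo}, \cite{HMMP}, \cite{DMMPS}. Random connecting
paths are used in \cite{BJ}, and together with the Local Lemma in \cite{LM}.
The entropy argument that replaces expansion comes from the study of harmonic
functions (see \cite{BDKY}). Sampling with the help of cut counting is due to
D.~Karger \cite{Ka}, and halving weights along alternating trails goes back to
J.~Petersen.

\section{Assumptions and Definitions}

\begin{assum}\label{basic}
Fix $d\ge3$ and put $b=d-1$. Implied constants, and the small positive
constants denoted by~$c$, depend only on~$d$. From now on, $X$ is a connected
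vertex-transitive graph of valence~$d$, order~$n$, and girth
$g\ge C_d\log\log n$, where $C_d$ is large. By enlarging~$C_d$, we may assume
that $n$ is large.

Let $k=2$ if $d=3$; otherwise define $k$ by $2^k<d\le2^{k+1}$. Put
\[
\Lambda=\log n,\qquad \ell=\Lambda^{103},\qquad r=\lceil\log_2\ell\rceil,
\qquad \delta=d^{-8400r}/\ell,\qquad \eps=\delta/\ell^4,
\]
\[
L=\Lambda^{11}/\eps,\qquad Q=\bigl(3d(k+1)L\bigr)^{k+1},\qquad
M=(\Lambda Q)^6 .
\]
Since $M=\Lambda^{O(1)}$, we may assume that $g$ exceeds any fixed multiple of
$\log M$. We omit immaterial roundings.
\end{assum}

We use the Local Lemma in the following form. It is obtained from the general
form by assigning the parameter $2\Pr(B)$ to each bad event~$B$.

\begin{lem}[Erd\H os--Lov\'asz \cite{EL}; Haeupler--Saha--Srinivasan
\cite{HSS}]\label{LLL}
Consider finitely many independent variables and finitely many bad events,
each involving between $1$ and~$q$ variables. Suppose that, for each variable,
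the probabilities of the bad events involving it have sum at most
$p\le1/(4q)$. Then, with positive probability, no bad event occurs.
Conditioning on this multiplies the probability of any event involving
$t$~variables by at most~$e^{4pt}$.
\end{lem}

Let $P^t_x$ be the distribution of simple random walk on~$X$ after $t$~steps
from~$x$.

\begin{lem}[cf.~\cite{BDKY}]\label{smooth}
For each $s\ge1$ there is $t=O(s^2\Lambda)$ with the following property. If
$x$ and~$y$ are joined by a walk of length $s'\le s$, and $t'\in\{t,t+1\}$
satisfies $t'-t\equiv s'\pmod 2$, then $P^t_x$ and $P^{t'}_y$ have total
variation distance at most~$1/10$.
\end{lem}

\begin{proof}
By transitivity, the entropy $h_t$ of $P^t_x$ does not depend on~$x$. Since
$0\le h_t\le\Lambda$, some $t\le50ds^2\Lambda$ has
$h_{t+1}-h_t\le1/(50ds^2)$. Now $P_x^{t+1}$ is the average of the~$P^t_y$ over
the neighbors $y$ of~$x$, so $h_{t+1}-h_t$ is the average of their relative
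entropies with respect to~$P_x^{t+1}$. By Pinsker's inequality, $P_y^t$ and
$P_x^{t+1}$ are within $1/(10s)$ whenever $x$ and~$y$ are adjacent. Apply this
along the walk, using the times $t$ and $t+1$ alternately.
\end{proof}

\begin{defn}
A walk is \emph{reduced} if it never traverses an edge and then immediately
its reverse. A \emph{ray} from a directed edge~$e$ is a uniformly random
reduced walk of a given length with first edge~$e$. Two rays \emph{meet} if
some vertex is visited by both at positive times.
\end{defn}

\begin{cor}\label{couple}
Suppose the tails of $e$ and~$f$ are at distance at most~$s$, where $s\ge1$,
and let $\lambda\ge s^2\Lambda^2$. Then rays of length~$\lambda$ from $e$
and~$f$ can be coupled so that they meet with probability at least~$3/4$.
\end{cor}

\begin{proof}
In the tree that covers~$X$, run a ray from a lift of~$e$ for four steps, and
then a simple random walk for $t$~steps. With probability at least $1-b^{-4}$,
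the latter never visits the tail of~$e$. Given this event and the final
distance from that tail, the endpoint is uniform among the vertices at that
distance in the branch of~$e$. So the geodesic to the endpoint, continued at
random to length~$\lambda$, is a ray. On the exceptional event, use an
independent ray instead. Do the same from~$f$ with $t'$~steps, where $t$
and~$t'$ come from Lemma~\ref{smooth} with $s+8$ in place of~$s$. The two
endpoints can be coupled to agree in~$X$ with probability at least $9/10$, and
$9/10-2/16>3/4$.
\end{proof}

In place of the orbits of a normal subgroup, we use the following partition.

\begin{defn}
Let $h=\lceil\log_bM\rceil$, and choose a maximal set of vertices at mutual
distances greater than~$2h$. A breadth-first forest grown from this set
partitions $V(X)$ into \emph{cells}. Each cell has at least $M$~vertices and
is spanned by a tree of depth at most $2h=o(\Lambda)$. Color each of these
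trees properly, with \emph{colors} $\sigma(v)=\pm1$. For a function~$y$
on~$E(X)$ and a cell~$\Gamma$, put
\[
\partial y(\Gamma)=\sum_{v\in\Gamma}\sigma(v)\sum_{e\ni v}y(e).
\]
\end{defn}

\begin{defn}
The double cover of~$X$ has vertices $(v,\pm1)$, and two arcs
$(u,1)\to(v,-1)$ and $(v,1)\to(u,-1)$ for each edge~$uv$. Contract each of the
connected sets $\Gamma_\pm=\{(v,\pm\sigma(v)):v\in\Gamma\}$ to a vertex, and
call the result~$\overline X$. A \emph{cut} is the set~$K$ of arcs between a
nonempty proper subset of a component of~$\overline X$ and the rest of that
component.

A function~$y$ on~$E(X)$ defines a flow with value $y(e)$ on both arcs
over~$e$. Its net outflow at~$\Gamma_\pm$ is $\pm\partial y(\Gamma)$. We write
$y(K)$ for its net value across~$K$, in either fixed direction.
\end{defn}

\begin{lem}\label{cuts}
The sum of $e^{-|K|/Q^6}$ over all cuts~$K$ is $o(1)$.
\end{lem}

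\begin{proof}
A cut $K$ separates two adjacent sets of the form~$\Gamma_\pm$. Start a simple
random walk on the double cover (ignoring directions) at a uniform vertex of
each. By Lemma~\ref{smooth} with $s=\Lambda$, the walks can be coupled so
that, with probability at least $9/10$, they reach a common vertex in
$O(\Lambda^3)$ steps. One of them then crosses~$K$. At any time, each walk is
at any given vertex with probability at most~$1/M$. Hence
$9/10=O(\Lambda^3|K|/M)$, so $|K|\ge\kappa=\Lambda^2Q^6$.

For each integer $i\ge1$, a $\kappa$-edge-connected multigraph on
$\nu$~vertices has at most $\nu^{2i}$ cuts of size at most~$i\kappa$
\cite{KS}. So the sum is at most
$\sum_{i\ge1}2(2n)^{2i+2}e^{-i\Lambda^2}=o(1)$.
\end{proof}

\begin{lem}\label{sample}
There is a set $S\subset E(X)$, with $O(\eps|\Gamma|)$ ends in each
cell~$\Gamma$, that has the following property. Suppose
$\xi\colon E(X)\to\mathbb R$ satisfies
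\begin{equation}\label{balanced}
|\xi(K)|\le\eps|K|/2\qquad\text{for every cut }K,
\end{equation}
and the numbers $\partial\xi(\Gamma)$ are integers with even sum. Then
$\partial\xi=\partial y$ for some integer-valued function~$y$ that is
supported on~$S$ and has $|y|\le2$.
\end{lem}

\begin{proof}
Put each edge in~$S$ independently with probability~$\eps$. By Chernoff's
inequality and Lemma~\ref{cuts}, we may assume that each cell~$\Gamma$
contains at most $2d\eps|\Gamma|$ ends, and each cut~$K$ contains at least
$\eps|K|/2$ arcs over~$S$. In particular, $S$ defines a connected multigraph
on the cells.

By the max-flow min-cut theorem, some flow with values in $\{-1,0,1\}$ on the
arcs over~$S$ has the same net outflows as~$\xi$ in~$\overline X$. Averaging
the two arcs over each edge gives a half-integral~$y$ with $|y|\le1$ and
$\partial y=\partial\xi$. The edges where $y$ is not an integer have an even
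number of ends in each cell, so they split into cycles of the multigraph.
Going around one such cycle, we can add $\pm1/2$ to its edges so that
$\partial y$ changes only at the starting cell. The change there is $0$
or~$\pm1$. In the latter case call the cycle \emph{unbalanced}; the sign of
the change is then ours to choose.

An integer-valued $y$ has $\sum_\Gamma\partial y(\Gamma)$ even, so the number
of unbalanced cycles is even. Join their starting cells in pairs by
edge-disjoint (possibly trivial) paths in a spanning tree of the multigraph.
Add $\pm1$ along each path so that $\partial y$ changes only at its ends, and
round the two corresponding cycles so that all the changes cancel.
\end{proof}

\section{Preliminaries on separated subgraphs}

Assumption~\ref{basic} remains in force. Our goal here is Lemma~\ref{link},
which adds any number of paths to a subgraph while keeping its parts away from
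each other.

\begin{defn}
An \emph{exit} of a subgraph~$H$ of~$X$ is a directed edge that is not in~$H$
but has its tail in~$H$. We say $H$ is \emph{$D$-separated} if no reduced walk
of length at most~$D$ begins with an exit and ends at a vertex of~$H$.
\end{defn}

A $1$-separated subgraph is induced. Deleting components of a subgraph
preserves its separation.

\begin{lem}\label{return}
Let $H$ be $2h$-separated. Suppose that no reduced walk of length at most~$h$
begins with~$e$ and ends in~$H$. Then, for each $t\ge1$, the probability that
$t$ is the first positive time at which a ray from~$e$ is in~$H$ is at
most~$b^{-h}$. The hypothesis on~$e$ holds for every exit, and for all but at
most one of the edges leaving any vertex outside~$H$.
\end{lem}

\begin{proof}
We may assume $t>h$. Condition on the first $t-h$ steps. Two continuations
that both first reach~$H$ at time~$t$ would combine into a reduced walk of
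length at most~$2h$ from an exit to~$H$. So at most one of the $b^h$
continuations does this. The last assertion follows in the same way.
\end{proof}

\begin{lem}\label{link}
Let $s\ge1$ and $\lambda=s^2\Lambda^2$, and let $a$ be an integer with
$a\le\lambda\le b^a$ and $20a<g$. Suppose $H$ is $20a$-separated, and we are
given disjoint pairs of exits, the two tails in each pair being at distance at
most~$s$. Then each pair can be joined by a path of length at most~$3\lambda$
that has the two exits as its end edges, in such a way that the paths are
internally disjoint from each other and from~$H$, and their union with~$H$ is
$a$-separated. (When the two tails coincide, the path is a cycle.)
\end{lem}

\begin{proof}
Call a ray of length~$\lambda$ from an exit \emph{bad} if some nonempty
initial segment of it, followed by at most $3a$ more edges, is a reduced walk
that returns to~$H$ or repeats a vertex. Since $20a<g$, the argument of
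Lemma~\ref{return} shows that a ray is at the same vertex at two given times
with probability at most~$b^{-10a}$. So a ray of length~$4\lambda$ returns
to~$H$ or repeats a vertex with probability $O(\lambda^2b^{-10a})$. A given
extension by at most $3a$ edges is followed with probability at
least~$b^{-3a}$. Therefore a ray is bad with probability
$O(\lambda^3b^{-7a})=o(1)$.

Independently for each pair, couple its two rays by Corollary~\ref{couple},
and condition on the event that they meet and neither is bad. This at most
doubles the probability of any event.

Rays of different pairs \emph{conflict} if they are joined by a walk of length
at most~$3a$ in $X-V(H)$. Fix one of the given exits~$e$. A conflict involving
its ray yields a reduced walk, of some length $t\le5\lambda$, that begins
with~$e$ and first returns to~$H$ at its end. This walk consists of a nonempty
initial segment of the ray from~$e$, then at most $3a$ edges, and then a
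reversed nonempty initial segment of the other ray. Its last edge identifies
the other ray. So a given walk arises with probability at most
$4\lambda^2b^{3a+1}b^{1-t}$. By Lemma~\ref{return}, the numbers $b^{1-t}$ have
sum at most $5\lambda b^{-10a}$ over all such walks. Hence the conflicts
involving any one pair have total probability $o(1)$, and Lemma~\ref{LLL} lets
us choose the rays with no conflicts.

For a pair with rays $\rho$ and~$\rho'$, choose $i,j\ge1$, with $i+j$ minimal,
so that $\rho_i$ is joined to~$\rho'_j$ by a path~$Z$ of length at most~$a$ in
$X-V(H)$. Follow $\rho$ to~$\rho_i$, then~$Z$, and then $\rho'$ backward. By
minimality this is a path (or cycle). The paths of different pairs are
internally disjoint because there are no conflicts.

If the union is not $a$-separated, then two of its vertices, possibly equal,
are joined by a nontrivial reduced walk of length at most~$a$ that is
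otherwise outside the union. They are not both in~$H$. If just one is in~$H$,
then a ray is bad. If they are internal to different paths, there is a
conflict. Suppose they are internal to the same path. If both lie on the part
formed by $\rho$ and~$Z$, or both on the part formed by $\rho'$ and~$Z$, then
a ray is bad. The remaining case contradicts the minimality of $i+j$.
\end{proof}

\section{An absorbing subgraph}

We begin with a fractional $2$-factor whose denominator is~$2^k$. If $d$ is
odd, then $X$ has a perfect matching \cite[Thm.~3.5.1]{GR}. With Petersen's
theorem that regular graphs of even valence split into $2$-factors, this shows
that $X$ has a $j$-factor whenever $0\le j\le d$ and $j\equiv d\pmod2$.

\begin{defn}
If $d=3$, let $m(e)=2$ on a perfect matching and $m(e)=3$ elsewhere, and put
$m_0=3$. If $d\ge4$, let $m(e)=2$ on a $(2^{k+1}-d)$-factor and $m(e)=1$
elsewhere, and put $m_0=1$. Thus $1\le m(e)<2^k$, the values of~$m$ at each
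vertex have sum~$2^{k+1}$, and each vertex is on an edge with $m(e)=m_0$.
\end{defn}

\begin{prop}\label{absorber}
There are $r$-separated subgraphs $R\subset H$ of~$X$, and a set of
\emph{ports}, which are exits of both $R$ and~$H$ and have distinct tails,
with the following properties. Let $Y$ be $X-V(R)$, with the ports attached as
dangling edges.
\begin{enumerate}
\item\label{ports} Every port has $m(e)=m_0$. In each cell~$\Gamma$, exactly
$\lceil\eps|\Gamma|\rceil$ vertices of each color are tails of ports.
\item\label{weights} There are integer weights $0\le w(e)\le2^k$ on the edges
of~$Y$, with sum $2^{k+1}$ at each vertex of~$Y$, such that $w=m$ outside
$E(H)$.
\item\label{shape} The graph $H-V(R)$ consists of disjoint trees of diameter
at most~$4$, joined by internally disjoint \emph{correction paths} of length
at least~$r$, along which $w-m$ is alternately $1$ and~$-1$.
\item\label{complete} Suppose $F\subset E(Y)$ has two edges at each vertex
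of~$Y$ and contains no cycle. Put $\xi=\one_F-2^{-k}w$ on~$E(Y)$ and $\xi=0$
elsewhere. If $\xi$ satisfies~\eqref{balanced}, then $X$ is hamiltonian.
\end{enumerate}
\end{prop}

\begin{proof}
We construct $R$ in three steps, verify~(\ref{complete}), and then
construct $H$ and~$w$.

\step{Step 1. The template.}
For every~$t$ there is an acyclic digraph of size $O(t)$, with $t$~input
sources and $t$~output sinks, in which any set of inputs can be joined to any
equally large set of outputs by disjoint paths \cite{Pi}. Replace each other
vertex by an edge, one end taking the incoming arcs and the other the outgoing
arcs. This gives a bipartite graph with $t$ \emph{terminals} of each color,
such that
\begin{equation}\label{robust}
\parbox{0.8\textwidth}{deleting equally many terminals of the two colors
always leaves a graph with a perfect matching.}
\end{equation}

Take such a graph $N_\Gamma$ for each cell~$\Gamma$, with $t$ a sufficiently
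large constant times $\eps|\Gamma|$. Attach dangling edges, which will become
the ports, to $\lceil\eps|\Gamma|\rceil$ terminals of each color. For each
edge~$uv$ of the set~$S$ of Lemma~\ref{sample}, add four \emph{wires} from the
graph of the cell of~$u$ to the graph of the cell of~$v$. Two are
\emph{positive}, and join terminals of colors $\sigma(u)$ and~$\sigma(v)$. Two
are \emph{negative}, and join terminals of colors $-\sigma(u)$
and~$-\sigma(v)$. No terminal is used twice. Call the result~$N$.

A \emph{selection} is a set of edges of~$N$, possibly including ports, that
covers every vertex exactly once. A vertex of degree at least~$4$ may be
replaced by a path of length~$2$ whose ends keep its color, one end taking two
of its edges and the other taking the rest. This does not change which sets of
ports and wires occur in selections. So we may assume that $N$ has maximum
degree at most~$3$, counting ports. Each $N_\Gamma$ still has even order and
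size $O(\eps|\Gamma|)$.

\step{Step 2. Sites and parity.}
Call $X$ \emph{odd} if it has an odd cycle of length at most~$\Lambda^{11}$.
In that case, fix a shortest odd cycle~$C$ and a vertex~$o$ of~$C$. Distances
along~$C$ equal distances in~$X$, so $C$ is $8400r$-separated.

In each cell~$\Gamma$, choose $\lceil\delta|\Gamma|\rceil$ independent uniform
vertices of each color, called \emph{sites}. If $X$ is odd, also choose
$\lceil\delta|\Gamma|\rceil$ independent \emph{spare cycles} $\varphi(C)$,
where $\varphi$ is uniform among the automorphisms with
$\varphi(o)\in\Gamma$. Each color class has at least $(|\Gamma|-1)/d$
vertices, so the expected number of these objects containing any given vertex
is $O(\delta\Lambda^{11})$. The expected number of other objects within
distance $8400r$ of a given one is thus
$O(\delta\Lambda^{22}d^{8400r})=o(1)$. By Lemma~\ref{LLL}, we may assume that
the objects are disjoint and their union is $8400r$-separated.

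We shall add paths in three rounds, using Lemma~\ref{link} with $a=420r$,
$21r$, and~$r$. Each path will be charged to a cell, and will be required to
have the same parity as a \emph{guide}, a given walk between its ends. In the
first round, the guides will have length at most~$\Lambda$ and start in the
cell charged. Let $\ell_1\ge\Lambda$ bound the lengths of the paths of that
round. Later guides will have length $O(\ell_1)$, and will start within
distance~$3$ of an earlier path charged to the same cell.

If $X$ is not odd, join the ends directly. Then $\ell_1=O(\Lambda^4)$, and the
later paths have length $O(\Lambda^{10})$. A path and its guide form a closed
walk of length less than~$\Lambda^{11}$, so their parities agree.

If $X$ is odd, take an unused spare cycle of the cell charged, and join the
two ends to two vertices that are as far apart on it as possible. Keep the arc
that gives the correct parity, and delete the edges and internal vertices of
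the other. Separation is preserved, because the deleted arc has length at
least $(g-1)/2$. The paths of the three rounds now have lengths
$O(\Lambda^{24})$, $O(\Lambda^{50})$, and $O(\Lambda^{102})$.

In either case, all lengths are at most~$\ell$. The numbers of paths charged
to~$\Gamma$ in the three rounds will be $O(\eps|\Gamma|\ell)$,
$O(\eps|\Gamma|\ell^2)$, and $O(\eps|\Gamma|\ell^3)$, so there are enough
sites and spare cycles. Those left unused are discarded at the end.

\step{Step 3. The subgraph $R$.}
Place the vertices of each $N_\Gamma$ at sites of~$\Gamma$ of the correct
colors, and reserve an exit with $m(e)=m_0$ for each port. In the first round,
realize every other edge of~$N$ by a path of odd length, called a
\emph{thread}. Its guide runs in the trees of the cells, and uses the edge
of~$S$ if it belongs to a wire. In the same round, build
$O(\eps|\Gamma|\ell)$ even cycles, each through a further site of~$\Gamma$,
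with trivial guides.

Give each vertex of the subdivided template enough \emph{stubs} to raise its
degree to~$3$. On each thread, pair off the stubs of consecutive internal
vertices. The stubs at the vertices of~$N_\Gamma$ can also be paired off,
because $N_\Gamma$ has even order and is incident with an even number of ports
and ends of wires. Assign to each pair of stubs one of the even cycles of the
corresponding cell, and discard the surplus cycles. Write an assigned cycle as
$v_0v_1\cdots v_{2h-1}$, with subscripts modulo~$2h$.

In the second round, add the following \emph{forced paths}, with geodesics as
guides. Join $v_0$ and~$v_1$ to the vertices carrying the two stubs. Join
$v_i$ to~$v_{-i}$ for $2\le i\le h-1$; the cycle with these paths is a
\emph{switch}. Finally, order all the switches cyclically, and join $v_h$ in
each switch to~$v_{-1}$ in the next. Every cell has a switch, and the vertices
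of any connected graph have a cyclic order with consecutive terms at distance
at most~$3$ \cite{Se}. Applying this to the adjacency graph of the cells, we
may assume that consecutive switches are at distance $O(\ell_1)$.

Let $R$ be the union of the threads, switches, and forced paths. It is
$21r$-separated and satisfies~(\ref{ports}).

Either perfect matching of the cycle of a switch, together with the forced
paths from~$v_i$ to~$v_{-i}$, covers the switch by two paths. When the
matching contains $v_0v_1$ (the switch is \emph{off}), these run from $v_0$
to~$v_1$ and from $v_{-1}$ to~$v_h$. Otherwise (the switch is \emph{on}), they
run from $v_0$ to~$v_{-1}$ and from $v_1$ to~$v_h$.

\step{Step 4. Proof of \textup{(\ref{complete})}.}
Since the threads are odd, a selection of~$N$ induces one of the subdivided
template. Its \emph{completion} consists of the unselected edges of threads,
all forced paths, and the matchings that turn all switches off. The completion
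and the unselected ports together have degree~$2$ at each vertex of~$R$.

Let $F$ be as in~(\ref{complete}). The sum of~$\xi$ at each vertex outside~$R$
is zero. By~(\ref{ports}), $\partial\xi(\Gamma)$ is therefore the sum of the
colors of the tails in~$\Gamma$ of the ports of~$F$. These integers have even
sum, because $F$ is a union of paths with a port at each end. Take $y$ from
Lemma~\ref{sample}. Select the ports that are not in~$F$ and, for each
$e\in S$, select $|y(e)|$ of its wires having the sign of~$y(e)$. In
$N_\Gamma$, the colors of the terminals covered so far have sum
$-\partial\xi(\Gamma)+\partial y(\Gamma)=0$. By~\eqref{robust}, this extends
to a selection.

Its completion and $F$ form a $2$-factor of~$X$. One cycle of this $2$-factor
contains the path from $v_{-1}$ to~$v_h$ in every switch. Every other cycle
meets~$R$, since $F$ has no cycle. It contains an edge $v_0v_1$ of some
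switch, because every vertex of~$R$ lies on a forced path or has only such
vertices as its neighbors in~$R$. Turn on one such switch for each of these
other cycles. Each change merges one more cycle into the first, so the result
is a Hamilton cycle.

\step{Step 5. The weights.}
By~\eqref{robust}, there is a selection with no ports and a selection with all
the ports. Let $R_1$ and~$R_0$, respectively, be their completions, and put
\[
u=m_0\one_{R_1}+(2^k-m_0)\one_{R_0}-m\qquad\text{on }E(R).
\]
Place $m(f)$ \emph{tokens} on each exit~$f$ of~$R$ that is not a port. The sum
of~$u$ at a vertex of~$R$ is the number of tokens on its exits. Replace each
edge $e$ of~$R$ by $|u(e)|\le2^k$ copies carrying the sign of~$u(e)$. At each
vertex, match every negative copy with a positive copy, and match the
remaining positive copies with the tokens. The resulting open trails have odd
length and pair off the tokens.

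We can make these trails short. All copies on forced paths are positive, and
each edge there has at least one copy. So a trail stops when it reaches an
internal vertex of a forced path. Go along each thread from one end. Whenever
trails that have come all the way from that end reach an internal vertex on
negative copies, turn one of them into the forced path there. At most $2^k$
trails start, and one is removed at every second vertex, so none traverses the
whole thread. Apart from its end edges, each trail therefore lies in two
threads or in the cycle of one switch. Its length is $O(\ell_1)$.

For each token on~$f$, choose a path of length~$2$ leading away from~$R$ from
the head of~$f$. Starting from the weights~$m$, add $1$ on its first edge and
subtract $1$ on its second. If $d\ge4$, use distinct first edges. If $d=3$,
use each of the two possible first edges~$e$ exactly $4-m(e)\le2$ times, and
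use distinct second edges. Adding these paths and the exits~$f$ to our
subgraph reduces its separation by at most~$6$.

In the third round, join the far ends of the paths of paired tokens by
correction paths of odd length, using the extended trails as guides. Along
each correction path, add $1,-1,\dots,1$ to the weights. Let $H$ be the
resulting subgraph and $w$ the resulting weights on~$Y$. The changes have sum
$m(f)$ at the head of each non-port exit~$f$ of~$R$, which compensates for the
absence of~$f$ from~$Y$, and sum zero at every other vertex of~$Y$. This
proves (\ref{weights}) and~(\ref{shape}).
\end{proof}

\section{Preliminaries on random rounding}

Fix $R$, $H$, $Y$, and~$w$ as in Proposition~\ref{absorber}, and call the
vertices outside~$H$ \emph{standard}. Let $\widetilde Y$ be the union of the
universal covers of the components of~$Y$, with dangling edges retained. We
now round $2^{-k}w$ to a $2$-factor of~$\widetilde Y$. The conclusion we need
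is Lemma~\ref{ball}.

\begin{defn}
Put $w_k=w$. For $j=k,\dots,1$, suppose $w_j$ has values in $\{0,\dots,2^j\}$
and sum $2^{j+1}$ at each vertex. At \emph{level}~$j$, give an edge no
\emph{lanes} if its weight is $0$ or~$2^j$, one lane if its weight is odd, and
two numbered lanes otherwise. At each vertex, the number of lanes is even and
no edge has more than half of them. So the lanes there can be paired, with no
pair on a single edge. Choose such a pairing uniformly, independently at each
vertex.

The pairings join the lanes into \emph{tracks}, each of which runs along a
path. Give the lanes of each track alternating signs $\pm1$, choosing between
the two possibilities by independent fair coins. Put
\[
w_{j-1}(e)=\tfrac12\bigl(w_j(e)+\text{the sum of the signs on }e\bigr).
\]
Then $w_{j-1}$ has values in $\{0,\dots,2^{j-1}\}$ and sum $2^j$ at each
vertex. Thus $w_0$ is the indicator of a $2$-factor, and its expectation is
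$2^{-k}w$. At level~$0$, give each edge of this $2$-factor one lane; the
tracks are its components.
\end{defn}

The \emph{history} of an edge is the list of the signs on its lanes. The
\emph{record} of a vertex consists of its pairings and the histories of its
edges. Let $\mu_v$ be the law of the record of~$v$. At each level, every
assignment of signs with sum zero at~$v$ has positive probability: by Hall's
theorem, the positive lanes can be matched to negative lanes on other edges.

A track meets a finite subtree~$T$ in a path. So the number of tracks meeting
$T$ is the number of pairs at its vertices minus the number of lanes on its
edges. Hence consistent records $\omega_v$, for $v\in V(T)$, have probability
\begin{equation}\label{product}
\prod_{v\in V(T)}\mu_v(\omega_v)\prod_{e\in E(T)}2^{n(e)},
\end{equation}
where $n(e)\le2k$ is the number of signs in the history of~$e$. In particular,
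if events $E_1$ and~$E_2$ are determined by finitely many records on opposite
sides of an edge, then
\begin{equation}\label{sides}
\Pr(E_1\cap E_2)\le4^k\Pr(E_1)\Pr(E_2).
\end{equation}

\begin{defn}
A \emph{state} at level~$j$ consists of a directed edge of~$Y$, a possible
history of it at the levels above~$j$, and one of the resulting lanes at
level~$j$. Let $\pi(s)$ be the probability of the history in~$s$. If $s$
enters a vertex and $s'$ leaves it, let $q(s,s')$ be the probability that both
histories occur and the two lanes are paired there. Call $(s,s')$ a
\emph{transition} if $q(s,s')>0$.
\end{defn}

Formula~\eqref{product} also holds if we stop just after the pairings of
level~$j$. It shows that a track is a Markov chain, with transition
probabilities $q(s,s')/\pi(s)$, until it leaves through a port. At each
vertex,
\begin{equation}\label{stationary}
\sum_{s'}q(s,s')=\pi(s)\qquad\text{and}\qquad\sum_sq(s,s')=\pi(s').
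\end{equation}
The reverse of a transition is a transition. There are only boundedly many
possibilities for the weights at a vertex, so all nonzero values of $\pi$
and~$q$ are at least~$c$.

\begin{lem}\label{turn}
Let $e\ne e'$ be edges at~$v$. If $d=3$, suppose the values of~$w$ at~$v$ are
$3,3,2$. If $d\ge4$, suppose they all lie in $\{1,2\}$, except that, for
$d\ge5$, one edge other than $e$ and~$e'$ may have weight~$3$. Then every
state entering~$v$ on~$e$ has a transition to~$e'$, unless $d=3$, the level
is~$2$, and $w(e)=w(e')=3$.
\end{lem}

\begin{proof}
Let $j$ be the level, and suppose first that $d=3$. At level~$2$, the two
lanes of the edge of weight~$2$ are paired with the other two edges, in either
order. Each of the three arrangements of $1,1,2$ can occur as~$w_1$, together
with any history of~$e$ that gives the correct value of $w_1(e)$. For $j=1$,
use the arrangement with $w_1(e)=w_1(e')=1$. For $j=0$, use one with
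$\{w_1(e),w_1(e')\}=\{1,2\}$.

Now suppose $d\ge4$. At any level above~$1$, a weight $1$ or~$2$ may stay the
same or decrease arbitrarily, and a weight~$3$ may become $1$ or~$2$, subject
only to the total being halved. Choose two more edges $e''$ and~$e'''$, where
$e''$ is the edge of weight~$3$ if there is one. Whatever the history of~$e$,
we can therefore arrange that the values of~$w_1$ on $e,e',e'',e'''$ are
$1,1,1,1$ or $2,1,1,0$, the latter being needed only if $j=0$. For $j\ge2$
there are at least six lanes, and for $j=1$ there are four lanes on distinct
edges, so any lane of~$e$ can be paired with a lane of~$e'$. For $j=0$, the
signs at level~$1$ can be chosen to give $w_0(e)=w_0(e')=1$.
\end{proof}

\begin{cor}\label{spread}
From any state, a track can reach a standard vertex within $20$ transitions,
unless it is leaving through a port. The probability that a given path of
length~$t$ in~$\widetilde Y$ lies in a single track is $O(e^{-ct})$.
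\end{cor}

\begin{proof}
Ports are attached at standard vertices. So it suffices to consider a possible
sequence of $20$ transitions, and show that at one of them the track could
have taken a different edge, which is incident with a standard vertex. If two
consecutive transitions are at standard vertices, this follows from
Lemma~\ref{turn}.

Otherwise, since $H$ is separated, the middle $18$ vertices form a path
in~$H$. By Proposition~\ref{absorber}(\ref{shape}), at least seven consecutive
ones are internal to a correction path. There the track uses an edge~$e$ with
$w(e)=m(e)-1$, followed by an edge~$f$ with $w(f)=m(f)+1$. This is impossible
if $d=4$, for then $w(e)=0$. If $d\ge5$, or if $d=3$ and $w(f)=3$, then
Lemma~\ref{turn} lets the track leave~$H$ at the head of~$e$. If $d=3$ and
$w(f)=4$, then the track is at level~$0$ and $f$ has no signs. At the head
of~$f$ it takes the edge~$f'$ outside~$H$ with probability $w(f')/4>0$.
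\end{proof}

\begin{lem}\label{short}
For each directed edge of~$\widetilde Y$, the probability that some track
through it continues in that direction for at least $L/3$ edges is $O(1/n)$.
\end{lem}

\begin{proof}
Fix a level, and let $f$ be a real function on its states that vanishes on the
states of ports. Put
\[
\|f\|^2=\sum_s\pi(s)f(s)^2,\qquad
\mathcal E(f)=\tfrac12\sum_{s,s'}q(s,s')\bigl(f(s)-f(s')\bigr)^2 .
\]
We claim that $\|f\|^2\le\Theta\,\mathcal E(f)$, where
$\Theta=\Lambda^9/\eps$.

Let $\phi(v)$ be the maximum of~$|f|$ over the states on edges at~$v$, and let
$\nabla(v)$ be the maximum of $|f(s)-f(s')|$ over the transitions at~$v$;
empty maxima are zero. Then $\|f\|^2=O(\sum\phi(v)^2)$ and
$\sum\nabla(v)^2=O(\mathcal E(f))$. At a standard vertex~$v$,
Lemma~\ref{turn} connects any state to a state on any prescribed edge by at
most two transitions, taken forward or backward. Hence
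\begin{equation}\label{gradient}
\phi(v)\le\phi(u)+2\nabla(v)
\end{equation}
for each neighbor $u$ of~$v$ in~$Y$, and $\phi(v)\le2\nabla(v)$ if $v$ is on a
port.

Assign each standard vertex~$v$ to a port whose tail is in its cell, with at
most $1/\eps$ vertices assigned to each port. Put $\lambda=\Lambda^4$. By
Lemma~\ref{return}, rays of length~$\lambda$ from that port and from a
suitable edge at~$v$ avoid~$H$ at all positive times with probability
$1-o(1)$. Couple them by Corollary~\ref{couple}, and condition on the event
that they meet and avoid~$H$. This gives a random walk of length at
most~$2\lambda$ from~$v$ to the head of the port, through standard vertices.
Rays preserve the uniform measure on directed edges, and the conditioning at
most doubles probabilities. So the expected total number of visits of all
these walks to any vertex is $O(\lambda/\eps)$. Summing \eqref{gradient} along
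the walks and using the Cauchy--Schwarz inequality, we obtain
\[
\sum_{v\text{ standard}}\phi(v)^2=O(\lambda^2/\eps)\sum_v\nabla(v)^2 .
\]
For any other vertex~$v$, Corollary~\ref{spread} bounds $\phi(v)$ by the value
of~$\phi$ at a standard vertex plus boundedly many values of~$\nabla$, all
within a bounded distance of~$v$. The claim follows.

Let $T$ be the transition operator restricted to the states that are not on
ports. By~\eqref{stationary}, $\|Tf\|\le\|f\|$ and
$\langle f,f-Tf\rangle=\mathcal E(f)$. So
\[
\bigl\|\tfrac12(I+T)f\bigr\|^2\le\|f\|^2-\tfrac12\mathcal E(f)
\le\bigl(1-\tfrac1{2\Theta}\bigr)\|f\|^2 .
\]
The survival probabilities $T^t\one$ decrease with~$t$, so, at every state,
\[
T^t\one\le\bigl(\tfrac12(I+T)\bigr)^t\one
=O\bigl(\sqrt n\,e^{-t/(4\Theta)}\bigr).
\]
Since $L=\Lambda^2\Theta$, this proves the lemma.
\end{proof}

\begin{defn}
Two vertices of~$\widetilde Y$ are \emph{close} if they are equal, or lie on a
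common track (of any level) at distance at most~$L$. Let $B_i(x)$ be the set
of vertices that can be reached from~$x$ by $i$ moves between close vertices.
\end{defn}

For every outcome of the process, $|B_{k+1}(x)|\le Q$ and
$|B_{2k+2}(x)|\le Q^2$.

\begin{lem}\label{ball}
Let $x\in V(\widetilde Y)$ and $B=B_{2k+2}(x)$. With probability at least
$1-Q^{-8}$, every track that meets~$B$ has at most $L$ edges, and $B$ projects
injectively to~$Y$.
\end{lem}

\begin{proof}
A vertex~$z$ is in~$B$ if and only if the geodesic from~$x$ to~$z$ is a union
of at most $2k+2$ pieces of tracks, each of length at most~$L$. So $B$ is a
subtree, and the event $z\in B$ is determined by the records of the vertices
that precede~$z$ on the geodesic.

Suppose a track with more than $L$ edges meets~$B$. Its vertex~$z$ nearest
to~$x$ is in~$B$, and from~$z$ it runs away from~$x$ for more than $L/2$
edges. Summing over~$z$ and using \eqref{sides} and Lemma~\ref{short}, we see
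that this has probability $O(Q^2/n)$.

Suppose that distinct $y,y'\in B$ have the same projection. Their distance is
at least~$g$, so we may assume that at least $g/2$ edges of the geodesic
from~$x$ to~$y$ are not on the geodesic from~$x$ to~$y'$. Put
$t=\lceil g/2\rceil-1$, and let $z$ be the vertex $t$~steps before~$y$. Since
$2t<g$, the pair $(z,y')$ determines~$y$. The event $\{z,y'\in B\}$ is
determined by records on the near side of the edge that leads into~$z$. On the
far side, some $t/(2k+2)$ consecutive edges of the path from~$z$ to~$y$ must
lie in one track. By Corollary~\ref{spread}, that has probability
$O(ge^{-cg})$. Since $\sum_{z,y'}\Pr(z,y'\in B)\le Q^4$,
inequality~\eqref{sides} bounds the total by $O(Q^4ge^{-cg})$.

Both bounds are $o(Q^{-8})$ by Assumption~\ref{basic}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We keep the notation of the last two sections. It remains to transfer the
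rounding process from $\widetilde Y$ to~$Y$, so that it produces a set~$F$ to
which Proposition~\ref{absorber}(\ref{complete}) applies.

First we store the randomness at the vertices. A \emph{label} of a vertex
lists an independent uniform pairing for each level and each possible vector
of weights there. If the vertex is on a port, the label also lists an
independent sign for each level and each possible lane of that port. Order the
ports of~$Y$ linearly. A track whose ends are ports with distinct projections
takes its sign from the end whose projection comes first. Every other track
uses an extra coin. With independent labels and coins on~$\widetilde Y$, this
is exactly the process of the preceding section.

\begin{defn}
For $j=k,\dots,0$ and $v\in V(\widetilde Y)$, the procedure $T_j(v)$ follows
every track of level~$j$ through~$v$, in both directions. At each vertex~$u$
that it visits, beginning with~$v$, it first runs $T_{j+1}(u)$, if $j<k$, to
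find $w_j$ on the edges at~$u$. It then reads the label of~$u$ to find the
pairing. If $j\ge1$, the ends of the tracks determine their signs, and hence
determine $w_{j-1}$ on the edges at~$v$.

The \emph{test} at~$v$ runs $T_0(v)$. It stops and \emph{fails} as soon as it
finds that a track has more than $L$ edges, or is about to read the label of a
vertex with the same projection as a different vertex already read.
\end{defn}

The tracks are followed in an order fixed on~$Y$. A test never uses an extra
coin, and the test at~$v$ stays within $B_{k+1}(v)$.

Now choose independent labels on~$Y$, and pull them back to~$\widetilde Y$.
The run of a test then depends only on the projection of its starting vertex,
so we may speak of the test at a vertex of~$Y$. Since a test never reads two
lifts of one vertex, its run has the same law as it has with independent
labels on~$\widetilde Y$. Closeness is symmetric, so, fixing the extra coins
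arbitrarily, we see that for every labeling of~$Y$,
\begin{equation}\label{reads}
\text{each test reads at most $Q$ labels, and each label is read by at most
$Q$ tests.}
\end{equation}

\begin{prop}\label{succeed}
With positive probability, no test fails. Conditioning on this multiplies the
probability of any event involving $t$~labels by at most $e^{4t/Q^7}$.
\end{prop}

\begin{proof}
Take a bad event for each possible failing run of each test. It prescribes the
values of the labels read, and there are at most $Q$ of them. Fix $x\in V(Y)$
and a lift~$\tilde x$. Translate each failing run that reads~$x$ by the unique
covering transformation that makes it read~$\tilde x$. This shows that the
total probability of the bad events involving~$x$ is the expected number, for
independent labels on~$\widetilde Y$, of tests that read~$\tilde x$ and fail.

Such a test starts in $B_{k+1}(\tilde x)$ and stays in $B_{2k+2}(\tilde x)$.
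So there are at most $Q$ of them, and by Lemma~\ref{ball} there are none with
probability at least $1-Q^{-8}$. Apply Lemma~\ref{LLL} with $q=Q$ and
$p=Q^{-7}$.
\end{proof}

For each edge~$e$ of~$Y$, fix a vertex of~$Y$ on it. Put $e$ into~$F$ if the
test at that vertex succeeds and finds $w_0(e)=1$. Define $\xi$ from~$F$ as in
Proposition~\ref{absorber}(\ref{complete}). The expectation of $w_0$ is
$2^{-k}w$, so Lemma~\ref{ball} gives $|\mathbb E\,\xi(e)|\le Q^{-8}$.

\begin{prop}\label{final}
There is a labeling of~$Y$ for which no test fails and $\xi$
satisfies~\eqref{balanced}.
\end{prop}

\begin{proof}
Fix a cut~$K$. Run the tests that determine $\xi(K)$, revealing each label
when it is first read. By~\eqref{reads}, this takes at most $Q|K|$ steps, and
changing any one label changes $\xi(K)$ by at most~$2dQ$. So the conditional
expectations of $\xi(K)$ form a martingale with at most $Q|K|$ increments,
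each at most $2dQ$ in absolute value. Since
$|\mathbb E\,\xi(K)|\le\eps|K|/4$ and $\eps\ge1/Q$, Azuma's inequality gives
\[
\Pr\bigl(|\xi(K)|>\eps|K|/2\bigr)\le2\exp\bigl(-c\eps^2|K|/Q^3\bigr)
\le2\exp\bigl(-c|K|/Q^5\bigr).
\]
This event is a disjoint union of events that each prescribe at most $Q|K|$
labels. By Proposition~\ref{succeed}, its probability given that no test fails
is at most
\[
2\exp\bigl(-c|K|/Q^5+4|K|/Q^6\bigr)\le2e^{-|K|/Q^6}.
\]
By Lemma~\ref{cuts}, the sum of these bounds over all cuts is less than~$1$.
\end{proof}

Choose the labels as in Proposition~\ref{final}. Since all tests succeed,
$w_0$ is invariant under covering transformations, and $F$ is the projection
of its support. So $F$ has two edges at each vertex of~$Y$. A cycle in~$F$
would lift to an infinite track of level~$0$, and then a test would fail.
Hence $F$ contains no cycle, and Proposition~\ref{absorber}(\ref{complete})
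shows that $X$ is hamiltonian. This proves Theorem~\ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{BDMP}
B.~Bedert, N.~Dragani\'c, A.~M\"uyesser, and M.~Pavez-Sign\'e,
The Lov\'asz conjecture holds for moderately dense Cayley graphs,
arXiv:2603.08675.

\bibitem{BDKY}
I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin,
Disorder, entropy and harmonic functions,
\emph{Ann. Probab.} \textbf{43} (2015) 2332--2373.

\bibitem{BJ}
D.~Brada\v c and O.~Janzer,
Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.

\bibitem{CHM}
D.~Christofides, J.~Hladk\'y, and A.~M\'ath\'e,
Hamilton cycles in dense vertex-transitive graphs,
\emph{J. Combin. Theory Ser. B} \textbf{109} (2014) 34--72.

\bibitem{DGMW}
E.~Dobson, H.~Gavlas, J.~Morris, and D.~Witte,
Automorphism groups with cyclic commutator subgroup and Hamilton cycles,
\emph{Discrete Math.} \textbf{189} (1998) 69--78.

\bibitem{DMMPS}
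N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy, and
B.~Sudakov,
Hamiltonicity of expanders: optimal bounds and applications,
\emph{Forum Math. Pi} \textbf{14} (2026) e23.

\bibitem{Eb}
S.~Eberhard, The trivial lower bound for the girth of $S_n$,
arXiv:1706.09972.

\bibitem{EL}
P.~Erd\H os and L.~Lov\'asz,
Problems and results on $3$-chromatic hypergraphs and some related questions,
in: \emph{Infinite and Finite Sets} (North-Holland, Amsterdam, 1975)
609--627.

\bibitem{GHSSV}
A.~Gamburd, S.~Hoory, M.~Shahshahani, A.~Shalev, and B.~Vir\'ag,
On the girth of random Cayley graphs,
\emph{Random Structures Algorithms} \textbf{35} (2009) 100--117.

\bibitem{GR}
C.~Godsil and G.~Royle, \emph{Algebraic Graph Theory}
(Springer, New York, 2001).

\bibitem{HSS}
B.~Haeupler, B.~Saha, and A.~Srinivasan,
New constructive aspects of the Lov\'asz Local Lemma,
\emph{J. ACM} \textbf{58} (2011) Art.~28.

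\bibitem{HMMP}
J.~Hyde, N.~Morrison, A.~M\"uyesser, and M.~Pavez-Sign\'e,
Spanning trees in pseudorandom graphs via sorting networks,
arXiv:2311.03185.

\bibitem{Ka}
D.~R.~Karger, Random sampling in cut, flow, and network design problems,
\emph{Math. Oper. Res.} \textbf{24} (1999) 383--413.

\bibitem{KS}
D.~R.~Karger and C.~Stein, A new approach to the minimum cut problem,
\emph{J. ACM} \textbf{43} (1996) 601--640.

\bibitem{KW}
K.~Keating and D.~Witte,
On Hamilton cycles in Cayley graphs in groups with cyclic commutator subgroup,
\emph{Ann. Discrete Math.} \textbf{27} (1985) 89--102.

\bibitem{LM}
B.~Li and A.~Methuku, A nearly linear bound for the Lov\'asz conjecture,
arXiv:2609.38135.

\bibitem{LS}
M.~W.~Liebeck and A.~Shalev, Girth, words and diameter, arXiv:1903.00748.

\bibitem{MZ}
J.~Ma and Z.~Zhao, Linear circumference in vertex-transitive graphs,
arXiv:2610.02053.

\bibitem{MMM}
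F.~Maghsoudi, D.~Maru\v si\v c, and B.~Miraftab,
Hamilton cycles in vertex-transitive graphs of prime-power order,
arXiv:2611.13415.

\bibitem{Mar}
G.~A.~Margulis,
Explicit constructions of graphs without short cycles and low density codes,
\emph{Combinatorica} \textbf{2} (1982) 71--78.

\bibitem{Mo}
R.~Montgomery, Spanning trees in random graphs,
\emph{Adv. Math.} \textbf{356} (2019) 106793.

\bibitem{Pi}
N.~Pippenger, Superconcentrators,
\emph{SIAM J. Comput.} \textbf{6} (1977) 298--304.

\bibitem{Se}
M.~Sekanina, On an ordering of the set of vertices of a connected graph,
\emph{Publ. Fac. Sci. Univ. Brno} \textbf{412} (1960) 137--142.

\end{thebibliography}
\end{document}
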